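\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{theom}{Theorem}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\inv}{^{-1}}
\newcommand{\ov}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbD}{\mathbb D}
\newcommand{\bbG}{\mathbb G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\sfE}{\mathsf E}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}
\title{Dimension and the classification of complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for domains with finite-dimensional automorphism group, the biholomorphism problem becomes strictly harder with every increase of the dimension, in the sense of Borel reducibility. For arbitrary complex manifolds with finite-dimensional automorphism group, it becomes strictly harder whenever the dimension increases by two. If the reductions are required to act on isomorphisms as well, no assumption on the automorphism groups is needed.
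\end{abstract}

\maketitle

\section{Introduction}
Our subject is the way in which the difficulty of classifying complex manifolds depends on their dimension. C.~Rosendal and J.~Zielinski \cite{RZ} showed that anything which can be coded by a compact metrizable space with countably many closed relations is Borel reducible to the complete orbit equivalence relation $\sfE_{\rm grp}$. By \cite{Sabok,Zielinski}, this bound is already attained by compacta with no relations at all. When isomorphisms must be isometric or bi-Lipschitz, the complexity changes, but it is again insensitive to the amount of structure \cite{RZ}. Complex structures, which are locally rigid but can be very flexible at infinity, turn out to behave differently: they give rise to an infinite hierarchy below $\sfE_{\rm grp}$.

The study of the biholomorphism problem from this angle is due to G.~Hjorth and A.~S.~Kechris \cite{HK}. They proved that conformal equivalence of Riemann surfaces is bireducible with the universal countable Borel equivalence relation, whereas from dimension $2$ onwards there is no classification by countable structures. This separates dimension $1$ from the others. To our knowledge, no separation between two higher dimensions has been obtained since, even for rigid manifolds. For comparison, the homeomorphism problems for manifolds of real dimensions $2$ and $3$ have the same complexity \cite{BS,IW}.

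All our manifolds are connected and second countable, and a \emph{domain} is a non-empty connected open subset of some $\bbC^\nu$. A complex manifold $M$ is \emph{rigid} if $\Aut(M)$ is trivial. We say that $\Aut(M)$ is \emph{finite-dimensional} if it is locally compact in the compact-open topology. By the Bochner--Montgomery theorem \cite[Chapter V]{MZ}, it is then a Lie group acting smoothly. This is the case, for example, whenever $\Aut(M)$ is countable. Let $\mathsf M_n$ be biholomorphism of complex manifolds of dimension at most $n$ with finite-dimensional automorphism group, and let $\mathsf D_n$ be its restriction to domains.

\begin{theom}[See Theorem \ref{domains}]
Biholomorphism of rigid domains in $\bbC^{n+1}$ is not Borel reducible to $\mathsf D_n$. Hence
$$
\mathsf D_1<_B\mathsf D_2<_B\mathsf D_3<_B\cdots<_B\sfE_{\rm grp}.
$$
\end{theom}

At the price of one dimension, the invariants may be abstract manifolds.

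\begin{theom}[See Theorem \ref{manifolds}]
Biholomorphism of rigid domains in $\bbC^{n+2}$ is not Borel reducible to $\mathsf M_n$. Hence $\mathsf M_n<_B\mathsf M_{n+2}$ for all $n\geqslant1$.
\end{theom}

The assumption on automorphism groups is used just once, to choose biholomorphisms coherently. It can therefore be dropped when the reduction is \emph{functorial}, that is, when it also assigns isomorphisms to isomorphisms in a Borel way that respects composition.

\begin{theom}[See Theorems \ref{manifolds} and \ref{domains}]
There is no functorial Borel reduction from domains in $\bbC^{n+1}$ to arbitrary domains in $\bbC^n$, nor from domains in $\bbC^{n+2}$ to arbitrary complex manifolds of dimension $n$.
\end{theom}

These statements are analogues of the theorem of S.~Adams and Kechris \cite{AK} that the classification of rigid torsion-free abelian groups grows strictly harder with the rank. S.~Thomas \cite{Thomas} later removed the rigidity assumption there. We have not been able to remove our assumption on automorphism groups for general Borel reductions, and we do not know whether $\mathsf M_n<_B\mathsf M_{n+1}$ for every $n$.

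The results of \cite{AK,Thomas} concern countable equivalence relations and rest on cocycle superrigidity. Ours rest on A.~N.~Kolmogorov's discovery \cite{Kolmogorov,KT} that metric entropy detects the number of variables of a space of holomorphic functions. Functions of $n$ variables act by shears on domains in $\bbC^{n+1}$, and the aim is to show that a manifold of smaller dimension has too little room for such an action. A Borel reduction, however, may round off Taylor coefficients and so destroy the small-scale structure that entropy measures. Thus, as in the work of R.~Dougherty and Hjorth \cite{DH} and L.~Ding \cite{Ding} on $\ell^p$-like relations, we first extract finite configurations from the reduction. These are grids of high dimension. We then restore the small scales by interpolation and apply the argument behind A.~S.~Besicovitch's volume inequality \cite{Besicovitch}. In the critical dimension the two entropies have the same order, and a further dichotomy is needed: a domain either has too few bounded holomorphic functions on its large compact subsets, or has so many that it cannot be deformed in the required way.

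The reader interested only in seeing that the hierarchy is infinite may stop after Section \ref{volume section}. The critical dimension is treated in Section \ref{domain section}.


\section{Preliminaries}\label{prelim}
\subsection{Marked manifolds}
We write $|z|$ for the maximum norm on $\bbC^\nu$ and $\bbD^\nu$ for the open unit polydisc. For $j\geqslant 1$, $B_j$ is the closed polydisc of radius $1-2^{-j}$ about $0$.

A \emph{marked manifold} $\cM=(M,(\varphi_i)_{i\geqslant1})$ is a complex manifold with a sequence of holomorphic charts $\varphi_i\colon U_i\to\bbD^\nu$, each onto $\bbD^\nu$, whose domains cover $M$. It is coded by its transition maps, and the codes form a standard Borel space; see \cite{HK,BS}. Those papers allow charts with arbitrary open ranges, from which ours are obtained in a Borel way by restricting to rational polydiscs. A domain $D$ is always marked as follows. We list, in a fixed order, the rational open polydiscs of radius at most $1$ whose closures lie in $D$, and map each onto $\bbD^\nu$ by a translation and a dilation. A Borel reduction to a class of manifolds is a Borel map into the space of codes that takes values in the class.

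A biholomorphism $T\colon\cM\to\cM'$ is \emph{$(j,\eta)$-small} if, for all $i\leqslant j$ and $z\in B_j$, the point $\varphi_i'T\varphi_i\inv(z)$ is defined and lies within $\eta$ of $z$. It is \emph{$j$-small} if it is $(j,2^{-j})$-small. This condition gets stronger as $j$ grows. The sets of $j$-small automorphisms form a neighbourhood basis at the identity of $\Aut(M)$.

\begin{lem}\label{small}
Let $j\geqslant2$. The inverse of a $j$-small map and the composite of two $j$-small maps are $(j-1)$-small. In each of the first $j$ charts, a $j$-small map is Lipschitz on $B_{j-1}$, with a constant depending only on $j$ and the dimension.
\end{lem}

\begin{proof}
Let $h=\varphi_i'T\varphi_i\inv$ and $w\in B_{j-1}$. The map $z\mapsto w+z-h(z)$ sends $B_j$ into itself. By Brouwer's theorem, $w=h(z)$ for some $z\in B_j$, and then $|z-w|\leqslant 2^{-j}$. The other statements follow from the triangle inequality and Cauchy's estimates.
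\end{proof}

\subsection{Biholomorphism as an orbit equivalence relation}
Let $\cQ=[-2,2]^{\mathbb N}$, with its usual metric, and let $\bbG={\rm Homeo}(\cQ)$. We use the homeomorphism extension theorem \cite[Section 5.3]{vanMill}: a homeomorphism between compact subsets of $[-1,1]^{\mathbb N}$ that moves points by less than $\eps$ extends to an element of $\bbG$ that moves points by less than $\eps$. The next proposition adapts \cite[Proposition 1]{RZ}, keeping track of small isomorphisms.

\begin{prop}\label{action}
Fix $n$. There are a Polish $\bbG$-space $Y$, a Borel map $\cM\mapsto y(\cM)\in Y$ on the marked manifolds of dimension at most $n$, and embeddings $\iota_\cM\colon M\to\cQ$, with the following properties.
\begin{enumerate}
\item Every $g\in\bbG$ with $g\cdot y(\cM)=y(\cM')$ induces a biholomorphism $\iota_{\cM'}\inv\, g\,\iota_\cM$, and every biholomorphism $M\to M'$ is induced in this way.
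\item For every $j$, there is an identity neighbourhood $V\subseteq\bbG$ whose elements induce only $j$-small biholomorphisms.
\item For every identity neighbourhood $V\subseteq\bbG$, there is $j$ so that every $j$-small biholomorphism is induced by an element of $V$.
\end{enumerate}
In particular, $\mathsf M_n\leqslant_B\sfE_{\rm grp}$.
\end{prop}

\begin{proof}
View all charts as taking values in $\bbC^n$. Choose continuous $\chi_l\colon\bbC^n\to[0,1]$ equal to $1$ on $B_l$ and to $0$ outside $B_{l+1}$. The functions $\chi_l(\varphi_i)\cdot(1,\varphi_i)$, extended by $0$, are continuous and compactly supported on $M$. Their real coordinates, listed in a fixed order, define an embedding $\iota=\iota_\cM$ of the one-point compactification $M\cup\{\infty\}$ into $[-1,1]^{\mathbb N}$, with $\iota(\infty)=0$.

Write $\mathcal K(\cdot)$ for the hyperspace of compact sets. Let $\mathcal O(\cM)$ be the set of pairs $(A,\Gamma)\in\mathcal K(\cQ)\times\mathcal K(\cQ\times\ov\bbD)$ for which there is a holomorphic $u\colon M\setminus\iota\inv(A)\to\ov\bbD$ with $(\iota(p),u(p))\in\Gamma$ for all $p$ in its domain. This set is compact by Montel's theorem. Put
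$$
y(\cM)=\big(\iota(M)\cup\{0\},\;0,\;\mathcal O(\cM)\big)\in Y=\mathcal K(\cQ)\times\cQ\times\mathcal K\big(\mathcal K(\cQ)\times\mathcal K(\cQ\times\ov\bbD)\big),
$$
where $\bbG$ acts on $Y$ in the natural way.

The first coordinate is clearly Borel in $\cM$. For the third, code $u$ by its values at the rational points of the charts, using $0$ where it is undefined. Being the code of a witness for $(A,\Gamma)$ is a Borel condition on $\cM,A,\Gamma$ and the code. For fixed $\cM,A,\Gamma$, the codes form a compact subset of $\ov\bbD{}^{\mathbb N}$. A Borel set with compact sections has Borel projection, and its section map is Borel \cite[28.8]{Kechris}. Applying this twice shows that $\cM\mapsto\mathcal O(\cM)$ is Borel.

(1) If $g\cdot y(\cM)=y(\cM')$, then $T=\iota_{\cM'}\inv g\iota_\cM$ is a homeomorphism $M\to M'$. Let $u$ be a coordinate of $\varphi_i$ and $\Gamma$ its graph over $\iota\varphi_i\inv(B_l)$. Choose $A$ with $M\setminus\iota\inv(A)=\varphi_i\inv({\rm int}\,B_l)$. Since $g\cdot(A,\Gamma)\in\mathcal O(\cM')$, the function $u\circ T\inv$ is holomorphic on $T\varphi_i\inv({\rm int}\,B_l)$. So $T$ is biholomorphic. Conversely, a biholomorphism extends to the one-point compactifications and thence to some $g\in\bbG$, which carries $y(\cM)$ to $y(\cM')$.

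(2) If $g$ is near the identity, then $\chi_j(\varphi_i'T)(1,\varphi_i'T)$ is uniformly near $\chi_j(\varphi_i)(1,\varphi_i)$ for $i\leqslant j$. The latter equals $(1,\varphi_i)$ on $\varphi_i\inv(B_j)$.

(3) Let $T$ be $j$-small and $i,l\leqslant j-2$. For each $p\in M$, either both $\chi_l(\varphi_i(p))$ and $\chi_l(\varphi_i'(Tp))$ vanish, or $|\varphi_i(p)-\varphi_i'(Tp)|\leqslant2^{1-j}$ by Lemma \ref{small}. So $\iota_{\cM'}T\iota_\cM\inv$ tends uniformly to the identity as $j\to\infty$, and the extension theorem applies.
\end{proof}

\subsection{Entropy}
Let $K$ be a compact subset of a bounded open set $L\subseteq\bbC^\nu$. We let $\Ent(K,L,t)$ be the logarithm of the largest number of holomorphic functions $L\to\ov\bbD$ whose mutual distances in the supremum norm on $K$ exceed $t$. Thus the unit ball of $H^\infty(L)$ is a union of $e^{\Ent(K,L,t)}$ sets of diameter at most $2t$ in that norm. If $K$ and $L$ are concentric polydiscs, then
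\begin{equation}\label{kolmogorov}
\Ent(K,L,t)\leqslant C_{K,L}\,(\log 1/t)^{\nu+1}\qquad(0<t\leqslant 1/2).
\end{equation}
This is seen by truncating Taylor series at degree $O(\log 1/t)$ and rounding the remaining $O((\log 1/t)^\nu)$ coefficients to $O(\log 1/t)$ digits \cite{KT}.


\section{A family of rigid domains}\label{rigid section}
From now on, fix $n\geqslant1$. Let $\|\cdot\|_r$ be the supremum norm on $r\ov\bbD{}^n$. Let $X$ be the separable Banach space of functions that are continuous on $\frac14\ov\bbD{}^n$ and holomorphic inside. The Fr\'echet space $F$ of holomorphic functions on $\bbD^n$ embeds continuously into $X$ by restriction. We define
$$
x\,\sfE_n\,x'\iff x'-x\in F.
$$

Choose a dense sequence $(z_l)_{l\geqslant1}$ in $\frac14\bbD^n$ in which $0$ occurs twice, some point $\zeta$ whose coordinates have distinct non-zero moduli occurs three times, and no other term is repeated. For $x\in X$, set
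$$
\Omega_x=(\bbD^n\times\bbC)\setminus\{(z_l,\,x(z_l)+l)\mid l\geqslant1\}.
$$
As $x$ is bounded, the deleted set is closed and discrete. So $\Omega_x$ is a domain in $\bbC^{n+1}$, and it depends on $x$ in a Borel way. The construction is in the spirit of \cite{HK}, and rigidification by discrete sets goes back to J.-P.~Rosay and W.~Rudin \cite{RR}.

\begin{prop}\label{rigid}
The domains $\Omega_x$ and $\Omega_{x'}$ are biholomorphic if and only if $x\,\sfE_n\,x'$. In that case the only biholomorphism is $(z,w)\mapsto(z,w+(x'-x)(z))$. In particular, every $\Omega_x$ is rigid.
\end{prop}

\begin{proof}
If $x'-x\in F$, the displayed map is a biholomorphism. Conversely, let $T\colon\Omega_x\to\Omega_{x'}$ be biholomorphic. By Hartogs' theorem and the maximum principle, applied to $T$ and $T\inv$, it extends to an automorphism of $\bbD^n\times\bbC$ that matches the deleted sets. Bounded entire functions are constant and injective ones are affine, so
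$$
T(z,w)=\big(\alpha(z),\,a(z)w+b(z)\big)
$$
with $\alpha\in\Aut(\bbD^n)$ and $a,b\in F$.

Counting deleted points in the fibres shows that $\alpha$ fixes $0$ and $\zeta$. An automorphism of $\bbD^n$ fixing $0$ permutes and rotates the coordinates, so $\alpha=\id$. Hence
$$
a(z_l)\big(x(z_l)+l\big)+b(z_l)=x'(z_l)+l
$$
for all large $l$. Dividing by $l$ gives $a(z_l)\to1$. Every tail of $(z_l)$ is dense in $\frac14\bbD^n$, so $a=1$ and then $b=x'-x$.
\end{proof}

It thus suffices to rule out reductions of $\sfE_n$.


\section{From reductions to grids}\label{grid section}
For the rest of the paper, suppose that $x\mapsto\cM_x$ is a Borel reduction of $\sfE_n$ to biholomorphism of marked manifolds of dimension at most $n$. Write $y_x=y(\cM_x)$ and $\iota_x=\iota_{\cM_x}$. The reduction is \emph{functorial} if there are biholomorphisms $T_{x,x'}\colon M_x\to M_{x'}$, for $x\,\sfE_n\,x'$, whose expressions in the charts depend in a Borel way on $(x,x')$ and which satisfy $T_{x',x''}T_{x,x'}=T_{x,x''}$.

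\subsection{Generic continuity}
The first half of the following lemma is a version of Hjorth's orbit continuity lemma \cite{Hjorth}. The second half uses that inequivalent points have inequivalent images.

\begin{lem}\label{continuity}
There is a comeagre set $C\subseteq X$ such that the following hold for all $x\in C$.
\begin{enumerate}
\item[(a)] For every $j$, there are neighbourhoods $O$ of $x$ in $X$ and $W$ of $0$ in $F$ so that, if $x',x''\in O\cap C$ and $x''-x'\in W$, then there is a $j$-small biholomorphism $\cM_{x'}\to\cM_{x''}$. In the functorial case, $T_{x',x''}$ is one such.
\item[(b)] For every neighbourhood $W$ of $0$ in $F$, there are $j$ and a neighbourhood $O$ of $x$ so that, if $x',x''\in O\cap C$ and there is a $j$-small biholomorphism $\cM_{x'}\to\cM_{x''}$, then $x''-x'\in W$.
\end{enumerate}
\end{lem}

\begin{proof}
By Jankov--von Neumann uniformisation \cite[18.1]{Kechris}, there is a Baire measurable $\gamma\colon X\times F\to\bbG$ with $\gamma(x,u)\cdot y_x=y_{x+u}$. In the functorial case, we choose $\gamma(x,u)$ so that it induces $T_{x,x+u}$. Likewise, there is a $\sigma(\mathbf\Sigma^1_1)$-measurable map $\pi$ from the saturation of $\{y_x\mid x\in X\}$ to $X$ such that $y_{\pi(y)}\in\bbG\cdot y$. Then
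$$
\beta(x,g)=\pi(g\cdot y_x)-x
$$
lies in $F$. The map $\beta\colon X\times\bbG\to F$ is Baire measurable, since Borel subsets of $F$ are Borel in $X$. Choose comeagre sets $Z\subseteq X\times F$ and $Z'\subseteq X\times\bbG$ on which $\gamma$ and $\beta$ are continuous. Let $C$ consist of the $x$ for which both sections $Z_x$ and $Z'_x$ are comeagre, and fix $x\in C$.

(a) Fix $u_0\in Z_x$. Let $x',x''\in C$ be near $x$, with $w=x''-x'$ near $0$ in $F$. There is $u$ arbitrarily near $u_0$ with $(x',u)\in Z$ and $(x'',u-w)\in Z$. Both $\gamma(x',u)$ and $\gamma(x'',u-w)$ are then near $\gamma(x,u_0)$. So $\gamma(x'',u-w)\inv\gamma(x',u)$ is near the identity. It carries $y_{x'}$ to $y_{x''}$, and in the functorial case it induces $T_{x',x''}$. Now use Proposition \ref{action}(2).

(b) Fix $g_0\in Z'_x$. Let $x',x''\in C$ be near $x$. By Proposition \ref{action}(3), we may assume that $y_{x''}=v\cdot y_{x'}$ with $v$ near the identity. Pick $g$ near $g_0$ with $(x'',g)\in Z'$ and $(x',gv)\in Z'$. As $g\cdot y_{x''}=gv\cdot y_{x'}$, we get
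$$
x''-x'=\beta(x',gv)-\beta(x'',g),
$$
and both terms on the right are near $\beta(x,g_0)$ in $F$.
\end{proof}

The lemma remains true if $C$ is made smaller. For $j_0,j\geqslant 1$ and rational $\eta>0$, let $X(j_0,j,\eta)$ be the set of $x$ such that every $(j_0,\eta)$-small automorphism of $\cM_x$ is $j$-small. These countably many sets are coanalytic, so they have the Baire property. Shrinking $C$, we arrange that each of them is relatively clopen in $C$. If the $\cM_x$ are domains, we also arrange that, for each $i$, the $i$th polydisc of the marking is a locally constant function of $x\in C$. Finally, we make $C$ invariant under translation by polynomials with rational coefficients.

Call $x\in C$ \emph{good} if $\Aut(M_x)$ is finite-dimensional or the reduction is functorial.

\subsection{Coherent grids}
For $m\geqslant1$, put
$$
d=m^n,\qquad k=8^{nm},\qquad \Lambda_m=\{0,\tfrac1k,\tfrac2k,\ldots,1\}^d\subseteq[0,1]^d .
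$$
Points $a,b\in\Lambda_m$ are \emph{neighbours} if all their coordinates differ by at most $1/k$. They are \emph{opposite} if some coordinate differs by $1$.

\begin{prop}\label{grids}
Let $x$ be good. For every $j_1$, there is $j_2$ with the following property. For every $j_3$, every neighbourhood $O$ of $x$ and all sufficiently large $m$, there are points $x_a\in O\cap C$ and biholomorphisms $T_a\colon\cM_x\to\cM_{x_a}$, for $a\in\Lambda_m$, such that
\begin{enumerate}
\item every $T_a$ is $j_1$-small,
\item $T_bT_a\inv$ is not $j_2$-small when $a$ and $b$ are opposite,
\item $T_bT_a\inv$ is $j_3$-small when $a$ and $b$ are neighbours.
\end{enumerate}
\end{prop}

\begin{proof}
We are free to increase $j_1$. Let $j_1'\geqslant j_1$ be an integer, to be specified below in terms of $x$ and $j_1$ only. Lemma \ref{continuity}(a), applied to $j_1'$, gives a neighbourhood of $0$ in $F$. It contains a set $\{w\mid\|w\|_{r_0}<\delta\}$ with $\frac12\leqslant r_0<1$. Fix a rational $r\in(r_0,1)$, and let $j_2$ be given by Lemma \ref{continuity}(b) for $W=\{w\mid\|w\|_r<1\}$.

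Index the $d$ coordinates of $\Lambda_m$ by the multi-indices $\alpha\in\{m,\ldots,2m-1\}^n$, and set
$$
w_a(z)=\sum_\alpha a_\alpha\,(z/r)^\alpha,\qquad x_a=x+w_a\in C.
$$
We have three estimates.
\begin{itemize}
\item For all $a$, $\|w_a\|_{r_0}\leqslant d(r_0/r)^{nm}$, which tends to $0$. So $x_a\to x$ in $X$, uniformly in $a$. Moreover, for large $m$, there are $j_1'$-small biholomorphisms between $\cM_x$ and $\cM_{x_a}$ in both directions.
\item If $a,b$ are opposite, then $\|w_a-w_b\|_r\geqslant1$ by Cauchy's estimate. So, for large $m$, no biholomorphism $\cM_{x_a}\to\cM_{x_b}$ is $j_2$-small.
\item If $a,b$ are neighbours, then $\|w_a-w_b\|_1\leqslant d\,4^{nm}/k$, which tends to $0$. So, for any given $j$ and large $m$, there is a $j$-small $R_{ab}\colon\cM_{x_a}\to\cM_{x_b}$.
\end{itemize}
Thus (2) holds for any choice of the $T_a$. In the functorial case, we take $j_1'=j_1$ and $T_a=T_{x,x_a}$, and we are done.

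Suppose now that $H=\Aut(M_x)$ is a Lie group. Choose $j_0$ so that the $j_0$-small automorphisms form a relatively compact set. An automorphism that is the identity on an open set is trivial. By compactness, therefore, for every $j$ there is $\eta$ with $x\in X(j_0,j,\eta)$. This set is relatively open in $C$, so it contains all the $x_a$ when $m$ is large.

We normalise the $T_a$ by means of a slice. The Lie algebra of $H$ is a finite-dimensional space of holomorphic vector fields. So there is a tuple $p=(p_1,\ldots,p_q)$ in $\varphi_1\inv(B_1)$ such that $h\mapsto hp$ is an immersion $H\to M_x^q$ at the identity. Take a small submanifold $\Sigma\subseteq M_x^q$ through $p$, transverse to this immersion and of complementary dimension. For a suitable open identity neighbourhood $N\subseteq H$, the map $(h,\sigma)\mapsto h\sigma$ is a homeomorphism of $N\times\Sigma$ onto a neighbourhood of $p$. Define $\theta(h\sigma)=h$ on this neighbourhood. Let $\Pi$ be the compact set of tuples within $2^{-j_1}$ of $p$ in the chart $\varphi_1$. Increasing $j_1$, we assume that $j_1\geqslant j_0+3$, that $\Pi\subseteq N\Sigma$, and that $N$ contains all $(j_1-2)$-small automorphisms.

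Let $p^a$ be the tuple in $M_{x_a}$ that has the same coordinates as $p$ in the first chart. Take $j_1'$-small maps $S_a'\colon\cM_{x_a}\to\cM_x$ and put
$$
S_a=\theta(S_a'p^a)\inv S_a',\qquad T_a=S_a\inv.
$$
Then $S_ap^a\in\Sigma$. Since $\theta(p)=\id$, we can specify $j_1'$ so large that $S_a$ is necessarily $(j_1+1)$-small. This gives (1).

For (3), fix $\eta$ with $x\in X(j_0,j_3+2,\eta)$. Let $a,b$ be neighbours and let $R_{ab}$ be $j$-small, where $j>\max(j_1,j_3)$. The automorphism $h=S_bR_{ab}S_a\inv$ is $(j_1-2)$-small, so it lies in $N$. Therefore
$$
h=\theta(hS_ap^a)=\theta(S_bR_{ab}p^a),\qquad\text{while}\qquad\theta(S_bp^b)=\id.
$$
By Lemma \ref{small}, the tuples $S_bR_{ab}p^a$ and $S_bp^b$ lie in $\Pi$ at distance $O(2^{-j})$ from each other. As $\theta$ is uniformly continuous on $\Pi$, it follows that $h\to\id$ as $j\to\infty$, uniformly in $a$, $b$ and $m$.

Now, in each of the first $j_0$ charts, $S_b$ maps $B_{j_0}$ into $B_{j_0+1}$, and $S_b\inv$ is Lipschitz on $B_{j_0+2}$ with a fixed constant. So we can fix $j$, independently of $m$, for which the automorphism $h'=S_b\inv hS_b$ of $\cM_{x_b}$ is $(j_0,\eta)$-small. For large $m$ we have $x_b\in X(j_0,j_3+2,\eta)$, and so $h'$ is $(j_3+2)$-small. Hence $T_bT_a\inv=S_b\inv S_a=(h')\inv R_{ab}$ is $j_3$-small.
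\end{proof}


\section{A volume estimate}\label{volume section}
We next show that grids as in Proposition \ref{grids} require a great deal of entropy.

\begin{lem}\label{volume}
Let $K\subseteq\bbC^\nu$ be compact, let $0<\eps\leqslant1$, let $K'$ be the closed $4\eps$-neighbourhood of $K$, and let $L\supseteq K'$ be bounded and open. For $i\leqslant J$ and $a\in\Lambda_m$, let $\psi^i_a$ be a biholomorphism from an open subset of a fixed manifold $M$ onto an open set containing $L$. Say that $b$ is \emph{$\delta$-close to $a$ on $A$} if, for all $i$ and all $z\in A$, the point $\psi_b^i(\psi_a^i)\inv(z)$ is defined and within $\delta$ of $z$.

Suppose that neighbours are always $\eps$-close on $L$, and that opposite points are never $3\eps$-close on $K$. Then
$$
d\log k\leqslant J\nu\cdot\Ent\big(K',L,\eps/2k^2\big).
$$
\end{lem}

\begin{proof}
The grid divides $[0,1]^d$ into $k^d$ closed cubes, which we call cells. For $p\in[0,1]^d$ and $b\in\Lambda_m$, let
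$$
\lambda_b(p)=\prod_\alpha\max\big(0,1-k|p_\alpha-b_\alpha|\big).
$$
These functions form a partition of unity. We call $\{b\mid\lambda_b(p)>0\}$ the support of $p$. It consists of vertices of every cell containing $p$. Define $\psi_p^i=\sum_b\lambda_b(p)\psi_b^i$, summing over the support of $p$, on the set where all terms are defined.

For each cell $\sigma$, choose a vertex $a(\sigma)$. For $p\in\sigma$, the map $h^i_p=\psi_p^i(\psi^i_{a(\sigma)})\inv-\id$ is holomorphic on $L$ and bounded by $\eps\leqslant 1$. Put
$$
\rho_\sigma(p,q)=\max_i\sup_{K'}|h_p^i-h_q^i|\qquad(p,q\in\sigma).
$$
This is a continuous pseudometric on $\sigma$. Write $E$ for the right-hand side of the inequality to be proved. Then $\sigma$ is a union of $e^E$ sets of $\rho_\sigma$-diameter at most $\eps/k^2$.

Let $\rho(p,q)$ be the infimum of $\sum_l\rho_{\sigma_l}(p_l,p_{l+1})$ over all chains $p=p_0,\ldots,p_N=q$ and cells $\sigma_l\ni p_l,p_{l+1}$. This is a continuous pseudometric on $[0,1]^d$.

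We claim that $\rho(p,q)\geqslant\eps$ whenever $p_\alpha=0$ and $q_\alpha=1$ for some $\alpha$. Otherwise, take a chain from $p$ to $q$ with sum less than $\eps$. Pick $a$ and $b$ in the supports of $p$ and $q$. They are opposite, so it suffices to show that $b$ is $3\eps$-close to $a$ on $K$. Fix $i$, which we suppress, and $z\in K$, and let $\xi=\psi_a\inv(z)$. We prove by induction on $l$ that $\psi_v(\xi)$ is defined and lies in $K'$ for all $v$ in the support of $p_l$, and that
$$
|\psi_{p_l}(\xi)-z|\leqslant\eps+\sum_{l'<l}\rho_{\sigma_{l'}}(p_{l'},p_{l'+1})\leqslant2\eps.
$$
For $l=0$, this holds because the support of $p_0$ consists of neighbours of $a$.

Assume it holds for $l$, and pick $v$ in the support of $p_l$. Since $\psi_v(\xi)\in L$, the point $\psi_u(\xi)$ is defined and within $\eps$ of $\psi_v(\xi)$ for every vertex $u$ of $\sigma_l$. By convexity, $\psi_{p_l}(\xi)$ is also within $\eps$ of $\psi_v(\xi)$. Hence $|\psi_u(\xi)-z|\leqslant4\eps$, so $\psi_u(\xi)\in K'$. This applies to all $u$ in the support of $p_{l+1}$. It also applies to $u=a(\sigma_l)$, which gives
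$$
|\psi_{p_{l+1}}(\xi)-\psi_{p_l}(\xi)|\leqslant\rho_{\sigma_l}(p_l,p_{l+1}).
$$
This completes the induction. Finally, $|\psi_b(\xi)-\psi_q(\xi)|\leqslant\eps$, so $|\psi_b(\xi)-z|\leqslant3\eps$. The claim follows.

Define a continuous map $\Phi\colon[0,1]^d\to[0,1]^d$ by
$$
\Phi_\alpha(p)=\min\big(1,\;\eps\inv\rho(p,\{q\mid q_\alpha=0\})\big).
$$
By the claim, $\Phi$ maps each face of the cube into itself. It is therefore surjective, by the Poincar\'e--Miranda theorem. On the other hand, its image is covered by $k^de^E$ cubes of side $k^{-2}$. Comparing volumes gives $1\leqslant k^de^Ek^{-2d}$, as required.
\end{proof}

\begin{prop}\label{dimension}
If $x$ is good, then $M_x$ has dimension $n$.
\end{prop}

\begin{proof}
Let $\nu\leqslant n$ be the dimension of $M_x$. Let $j_2$ be given by Proposition \ref{grids} for $j_1=1$, and take $j_3=j_2+4$. For large $m$, let $\psi_a^i$ be the composite of $T_a$ with the $i$th chart of $\cM_{x_a}$. By Proposition \ref{grids}(2) and (3), Lemma \ref{volume} applies with
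$$
J=j_2,\qquad K=B_{j_2},\qquad\eps=2^{-j_2-4},\qquad L={\rm int}\,B_{j_2+2}.
$$
By \eqref{kolmogorov}, we get $(3n\log2)\,m^{n+1}=d\log k=O(m^{\nu+1})$ as $m\to\infty$. So $\nu=n$.
\end{proof}

\begin{thm}\label{manifolds}
Let $n\geqslant1$. Biholomorphism of rigid domains in $\bbC^{n+2}$ is not Borel reducible to $\mathsf M_n$. Nor does it admit a functorial Borel reduction to biholomorphism of arbitrary complex manifolds of dimension at most $n$. In particular, $\mathsf M_n<_B\mathsf M_{n+2}$.
\end{thm}

\begin{proof}
Composing such a reduction with the one from Proposition \ref{rigid} gives a reduction of $\sfE_{n+1}$ for which every point of $C$ is good. This contradicts Proposition \ref{dimension}, applied with $n+1$ in place of $n$.
\end{proof}


\section{Domains in the critical dimension}\label{domain section}
In dimension $n$, both sides of the inequality in Lemma \ref{volume} may have order $m^{n+1}$. However, for domains we may enlarge $L$ at will, which does not affect the left-hand side. This suggests the following case distinction.

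\begin{defn}
A domain $D\subseteq\bbC^n$ is \emph{$(K,c)$-rich}, where $K\subseteq D$ is compact and $c>0$, if for every open $L$ with $K\subseteq L\Subset D$ we have
$$
\Ent(K,L,e^{-m})\geqslant c\,m^{n+1}\quad\text{for infinitely many }m.
$$
It is \emph{rich} if it is $(K,c)$-rich for some $K$ and $c$.
\end{defn}

\subsection{Rigidity of rich domains}
For a closed polydisc $P$, all of whose radii are equal, we write $tP$ for the concentric polydisc dilated by $t$. The next lemma says that a chain of biholomorphisms of a rich domain which stays near the identity on a small set must stay near the identity on a large one. It is essential that the length of the chain plays no role.

\begin{lem}\label{chains}
Let $P\subseteq K\subseteq L\subseteq\bbC^n$, where $P$ is a closed polydisc, $K$ is compact and $L$ is a bounded domain. For all $c,\eps>0$, there is $\eta>0$ with the following property.

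Let $D$ be a $(K,c)$-rich domain. Let $T_0=\id,T_1,\ldots,T_N$ be biholomorphisms of $D$ onto domains containing $\ov L$, and suppose that, for all $l$,
$$
|T_l-\id|\leqslant\eta\ \text{ on }P\qquad\text{and}\qquad|T_{l+1}T_l\inv-\id|\leqslant1\ \text{ on }L.
$$
Then $|T_N-\id|\leqslant\eps$ on $K$.
\end{lem}

\begin{proof}
Decreasing $\eps$, we assume that $\eps\leqslant 1$ and that the closed $2\eps$-neighbourhood $K'$ of $K$ lies in $L$. Fix $R\geqslant2$ with $L\subseteq(R-1)\bbD^n$. We begin with three facts, in which the constants depend only on $P,K,L,\eps,R$.

\smallskip
(i) \emph{There is $\kappa\in(0,1)$ such that $\sup_{K'}|g|\leqslant(\sup_{\frac12P}|g|)^\kappa(\sup_L|g|)^{1-\kappa}$ for all bounded holomorphic $g$ on $L$.} This is the two-constants theorem. It follows by applying Hadamard's three-circles theorem along chains of balls in the connected set $L$.

\smallskip
(ii) \emph{There is $A_1$ with the following property. Let $m\geqslant1$, and let $g_1,\ldots,g_n$ be holomorphic on $L$ with $|g_\nu|\leqslant2$ and $\sup_K|g_\nu|\geqslant e^{-m}$. Then every $z_0\in K$ is the centre of a closed disc $\Delta$ of radius at most $\eps$, lying in a complex line, such that $|g_\nu|\geqslant e^{-A_1m}$ on $\partial\Delta$ for all $\nu$.}

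Indeed, the functions $\frac1m\log|g_\nu/2|$ are subharmonic and non-positive on $L$, and their suprema over $K$ are at least $-2$. Such functions form a bounded subset of $L^1_{\rm loc}(L)$ \cite[Theorem 3.2.12]{Hormander}. So $g=\prod_\nu(g_\nu/2)$ satisfies $|g(z_1)|\geqslant e^{-A_0m}$ at some $z_1\neq z_0$ within $\eps/50$ of $z_0$, where $A_0$ is a constant. Restrict $g$ to the complex line through $z_0$ and $z_1$. There it is bounded by $1$ on the disc of radius $\eps$ about $z_1$. By Cartan's minimum modulus theorem \cite[Chapter I, Theorem 11]{Levin}, we have $|g|\geqslant e^{-A_1m}$ on the disc of radius $\eps/6$ about $z_1$, outside a family of discs whose radii sum to at most $\eps/50$. Some circle about $z_0$ with radius between $\eps/20$ and $\eps/10$ avoids these discs. As $|g_\nu|\geqslant|g|$, this proves (ii).

\smallskip
(iii) \emph{There is $A_2$ with the following property. If a polynomial $f$ in one variable has degree less than $m$ and a coefficient of modulus at least $e^{-A_1m}$, then $\sup_E|f|\geqslant e^{-A_2m}$ for every continuum $E\subseteq R\ov\bbD$ of diameter at least $\eps$.}

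Indeed, we can pick $y_0,\ldots,y_{m-1}\in E$ with $|y_j-y_0|=j\eps/m$, so that $|y_j-y_l|\geqslant|j-l|\eps/m$. Lagrange interpolation gives
$$
\sup_{\ov\bbD}|f|\leqslant\sup_E|f|\sum_{j<m}\frac{\big((R+1)m/\eps\big)^{m-1}}{j!\,(m-1-j)!}\leqslant\Big(\frac{2e(R+1)}\eps\Big)^m\sup_E|f|,
$$
and the left-hand side dominates every coefficient of $f$.

\smallskip
Fix $A>0$ so large that $4Re^{-\kappa A}<e^{-A_2}$. Given $D$ and the $T_l$, choose an open set $L^*\Subset D$ containing all the sets $T_l\inv(\ov L)$. We construct auxiliary functions by the pigeonhole principle, as in Siegel's lemma.

\smallskip
\emph{Claim. If $\eta$ is small enough in terms of $P,L,R,A,c$, then there are $m$ and functions
$$
s_\nu(z,y)=\sum_{j<m}s_{\nu,j}(z)\,y^j\qquad(\nu=1,\ldots,n)
$$
with the following properties. Each $s_{\nu,j}$ is holomorphic and bounded by $2$ on $L^*$. For each $\nu$, some coefficient $g_\nu=s_{\nu,j}$ has $\sup_K|g_\nu|\geqslant e^{-m}$. Finally,
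$$
|s_\nu(z,y)|\leqslant e^{-Am}\quad\text{whenever }z\in P\text{ and }|y-z_\nu|\leqslant\eta,
$$
where $z_\nu$ is the $\nu$th coordinate of $z$.}

By richness, there are arbitrarily large $m$ for which the unit ball of $H^\infty(L^*)$ contains $\exp(cm^{n+1})$ functions that are $e^{-m}$-separated on $K$. Using these as coefficients, we form at least $\exp(cm^{n+2})$ polynomials in $y$ of degree less than $m$. Each is bounded by $(2R)^m$ on $L\times R\ov\bbD$. Fix $\nu$ and expand each of them as $\sum_jb_j(z)(y-z_\nu)^j$. By Cauchy's estimate, $|b_j|\leqslant(2R)^m$ on $L$.

Let $\delta>0$. Sort the polynomials into classes so that, within a class, each of the functions $b_j$ with $j<\delta m$ varies by at most $e^{-Am}/4$ on $P$. Since $L$ contains a larger polydisc concentric with $P$, \eqref{kolmogorov} shows that $\exp(\lceil\delta m\rceil C_1m^{n+1})$ classes suffice, where $C_1$ depends only on $P,L,R,A$. Fix $\delta=c/2C_1$. For large $m$, two distinct polynomials then lie in the same class. Let $s_\nu$ be their difference.

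Take $\eta\leqslant\frac12$ with $\eta^\delta\leqslant e^{-A}/16R$. For $z\in P$ and $|y-z_\nu|\leqslant\eta$, the terms of $s_\nu$ with $j<\delta m$ contribute at most $e^{-Am}/2$. The remaining terms contribute at most $4(2R)^m\eta^{\delta m}\leqslant e^{-Am}/2$. This proves the claim. Note that $m$ depends on $L^*$, but $\eta$ does not.

\smallskip
We also take $\eta$ to be less than half the radius of $P$. Then $T_l\inv(\frac12P)\subseteq P$, by Brouwer's theorem as in Lemma \ref{small}. For $l<N$ and $\tau\in[0,1]$, define $T_{l+\tau}=(1-\tau)T_l+\tau T_{l+1}\colon D\to\bbC^n$. The function
$$
w\mapsto s_\nu\big(T_l\inv w,\;(T_{l+\tau}T_l\inv w)_\nu\big)
$$
is holomorphic on $L$. It is bounded by $(4R)^m$ on $L$ and by $e^{-Am}$ on $\frac12P$. So (i) and the choice of $A$ give
\begin{equation}\label{tiny}
\big|s_\nu\big(z,(T_{l+\tau}z)_\nu\big)\big|<e^{-A_2m}\qquad\text{whenever }T_lz\in K'.
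\end{equation}

Now let $\Delta$ be the disc given by (ii) about an arbitrary point of $K$, and fix $z\in\partial\Delta$. We claim that the path $t\mapsto T_tz$, for $t\in[0,N]$, stays at distance less than $\eps$ from $z$. If not, let $t^*$ be the first time at which the distance equals $\eps$, and let $\nu$ be a coordinate in which it is attained. Then $T_lz\in K'$ for all integers $l\leqslant t^*$. So, by \eqref{tiny}, the polynomial $s_\nu(z,\cdot)$ has modulus less than $e^{-A_2m}$ on the continuum $\{(T_tz)_\nu\mid t\leqslant t^*\}$, which has diameter at least $\eps$. But its coefficient $g_\nu(z)$ has modulus at least $e^{-A_1m}$. This contradicts (iii).

Thus $|T_N-\id|<\eps$ on $\partial\Delta$. By the maximum principle, the same holds at the centre of $\Delta$.
\end{proof}

\subsection{The separation}
We need the $d$-dimensional Hex theorem \cite{Gale}: if $\Lambda_m$ is coloured with at most $d$ colours, then there is a monochromatic sequence $a_0,\ldots,a_N$ in which consecutive terms are neighbours and $a_0,a_N$ are opposite.

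\begin{thm}\label{domains}
Let $n\geqslant1$. Biholomorphism of rigid domains in $\bbC^{n+1}$ is not Borel reducible to $\mathsf D_n$. Nor does it admit a functorial Borel reduction to biholomorphism of arbitrary domains of dimension at most $n$. In particular, $\mathsf D_n<_B\mathsf D_{n+1}$.
\end{thm}

\begin{proof}
Suppose otherwise. By Proposition \ref{rigid}, there is a reduction $x\mapsto\cM_x$ of $\sfE_n$ whose values are domains and which has a good point $x$. By Proposition \ref{dimension}, $M_x\subseteq\bbC^n$.

Let $K_j=\bigcup_{i\leqslant j}\varphi_i\inv(B_j)\subseteq M_x$. These compact sets increase, and their interiors cover $M_x$. For fixed $j$, all $x'\in C$ near $x$ have the same first $j$ charts as $x$, so $K_j\subseteq M_{x'}$. Hence there is $\eps_j>0$ such that, for $x',x''\in C$ near $x$ and any biholomorphism $T\colon M_{x'}\to M_{x''}$,
$$
\sup_{K_j}|T-\id|\leqslant\eps_j\quad\Longrightarrow\quad T\text{ is $j$-small}\quad\Longrightarrow\quad\sup_{K_j}|T-\id|\leqslant2^{-j}.
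$$
When applying Proposition \ref{grids}, we always take $O$ small enough for this to hold for $j=j_1,j_2,j_3$.

\smallskip
\emph{Case 1: $M_x$ is not rich.} Let $j_2$ correspond to $j_1=1$, and put $K=K_{j_2}$. Choose $0<\eps\leqslant\min(1,\eps_{j_2}/3)$ so that the closed $4\eps$-neighbourhood $K'$ of $K$ lies in $M_x$. Let $c=(5n)^{-n-1}$. As $M_x$ is not $(K',c)$-rich, there is an open $L$ with $K'\subseteq L\Subset M_x$ such that
$$
\Ent(K',L,e^{-5nm})<c\,(5nm)^{n+1}=m^{n+1}
$$
for all large $m$. Pick $j_3$ with $L\subseteq K_{j_3}$ and $2^{-j_3}\leqslant\eps$. For large $m$, Lemma \ref{volume} applies with $J=1$ and $\psi_a=T_a$. Also $\eps/2k^2=\frac\eps2\,64^{-nm}\geqslant e^{-5nm}$. We obtain
$$
(3n\log2)\,m^{n+1}=d\log k\leqslant n\,m^{n+1},
$$
which is absurd.

\smallskip
\emph{Case 2: $M_x$ is $(K_0,c)$-rich for some $K_0$ and $c$.} Fix a closed polydisc $P$ with $3P\subseteq M_x$. Choose $j_1$ so that $2^{-j_1}$ is less than the radius of $P$, and so that $K_{j_1}$ contains both $3P$ and the closed $2^{-j_1}$-neighbourhood of $K_0$. Let $j_2$ correspond to $j_1$, and put $K=K_{j_1}\cup K_{j_2}$. Choose a domain $L$ with $K\subseteq L\Subset M_x$, and $j_3$ with $\ov L\subseteq K_{j_3}$. Let $\eta$ be given by Lemma \ref{chains} for $P,K,L,c$ and $\eps=\eps_{j_2}$.

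Consider the maps $T_a$, for $a\in\Lambda_m$ and $m$ large. Each is within $2^{-j_1}$ of the identity on $K_{j_1}$. This has three consequences.
\begin{itemize}
\item We have $T_a(K_0)\subseteq K$. Entropy is a biholomorphic invariant and increases with the compact set, so $M_{x_a}$ is $(K,c)$-rich.
\item By Brouwer's theorem, $T_a\inv(P)\subseteq2P$.
\item The $T_a$ are uniformly bounded on $3P$. By Montel's theorem, we can colour $\Lambda_m$, with a number of colours independent of $m$, so that $|T_a-T_b|\leqslant\eta$ on $2P$ whenever $a$ and $b$ have the same colour.
\end{itemize}
For large $m$, the Hex theorem provides a monochromatic chain of neighbours $a_0,\ldots,a_N$ with opposite ends. The maps $T_{a_l}T_{a_0}\inv$, defined on $D=M_{x_{a_0}}$, are within $\eta$ of the identity on $P$. Their images contain $\ov L$. The successive quotients $T_{a_{l+1}}T_{a_l}\inv$ are $j_3$-small, and hence within $1$ of the identity on $L$.

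By Lemma \ref{chains}, $T_{a_N}T_{a_0}\inv$ is within $\eps_{j_2}$ of the identity on $K_{j_2}$. It is therefore $j_2$-small, which contradicts Proposition \ref{grids}(2).
\end{proof}

\end{document}
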